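\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}

\title{Random triangulated 3-manifolds are not hyperbolic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Z}{\mathbb Z}
\newcommand{\cost}{\operatorname{cost}}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\begin{abstract}
We prove that, among the triangulations of closed orientable $3$-manifolds with $n$ tetrahedra, the proportion of those whose manifold is hyperbolic tends to $0$ superexponentially fast. More precisely, there are $n^{n/3+o(n)}$ triangulations in all, at most $n^{0.33n+o(n)}$ of them give irreducible manifolds, and almost all of them give manifolds with more than $n/400$ summands $S^1\times S^2$.
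\end{abstract}

\maketitle

Belousov and Malyutin~\cite{BM19}, continuing~\cite{Mal18} and~\cite{Mal19}, showed that hyperbolic knots fail to be generic among prime knots ordered by crossing number. The introduction to~\cite{Mal19} points out that the genericity of hyperbolic $3$-manifolds is open to a similar objection. This note settles the question in the most direct model of a random closed $3$-manifold, where $n$ tetrahedra are glued along their faces, uniformly among all gluings that produce a closed orientable manifold. We count these triangulations up to a factor $n^{o(n)}$ (Theorem~\ref{th:count}). We also prove that the manifold is almost never hyperbolic, since it almost always has linearly many summands $S^1\times S^2$ (Theorem~\ref{th:main}).

Dunfield and Thurston~\cite[Section~2]{DT06} examined this model, showed that an unconditioned gluing is almost never a manifold, and turned to Heegaard splittings. Hyperbolic manifolds are generic for random Heegaard splittings~\cite{Mah10}, for surgeries on random braid closures~\cite{WZ26}, and for the manifolds with boundary made of randomly glued truncated tetrahedra~\cite{PR22}. To our knowledge, neither the growth exponent nor the typical geometry was known for closed triangulations. The closest result is due to Chapuy and Perarnau~\cite{CP21}, who found that the triangulations with properly $4$-coloured vertices number $n^{n/6}$ up to exponential factors; see also~\cite{Riv13}.

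The method of~\cite{BM19} compares the cost of a bounded local modification with an exponential bound on the number of knots. Triangulations grow superexponentially, so here we have to identify the families that dominate the count. An explicit family has $n^{n/3-o(n)}$ members (Lemma~\ref{lem:lower}). For the upper bounds, we cut the vertex links into bounded pieces and rebuild the triangulation piece by piece in a random order. Most edges are then forced by earlier ones, and each of the others costs a factor~$n$ (Lemma~\ref{lem:code}). On average at most about $n/3$ such factors are needed (Lemma~\ref{lem:third}). The average is strictly smaller unless the triangulation contains certain spheres (Lemma~\ref{lem:gap}), and these spheres add to the count only if they are nonseparating (Lemma~\ref{lem:split}).

Several ingredients have precedents. Counting by forced gluings goes back to~\cite{DJ95} and~\cite{BZ11}, and the planarity of links is used for counting in~\cite{CP21}. Averaging the number of components of lower links over all vertex orders is the idea behind the $\mu$-vector of Bagchi and Datta~\cite{BD14}. Surgery on spheres visible in a triangulation is in the spirit of~\cite{JR03}.

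\begin{definition}[gluings and triangulations]
A \emph{gluing} is a finite set of oriented tetrahedra, some of whose faces are identified in pairs by orientation-reversing affine maps. The other faces are \emph{free}. The \emph{vertices}, \emph{edges} and \emph{triangles} of a gluing are the resulting classes of vertices, edges and faces. An edge whose endpoints coincide is a \emph{loop}.

A \emph{corner} is a small triangle cutting off a vertex of a tetrahedron. The corners at a vertex~$y$ form a connected oriented surface, the \emph{link} of~$y$. Because of the orientations, no edge is identified with itself in reverse. So each edge has two ends, and these are vertices of links.

A \emph{triangulation} is a connected gluing without free faces in which every link is a sphere. Equivalently, it is a gluing whose underlying space is a closed connected $3$-manifold. We count triangulations up to orientation-preserving isomorphism. A triangulation with $n$ tetrahedra has at most $12n$ automorphisms.
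\end{definition}

\begin{definition}[folded tetrahedra]
A tetrahedron $ABCD$ of a gluing is \emph{folded} if its faces $ABC$ and $ABD$ are identified by the map fixing $A$ and~$B$. The edge $AB$ is its \emph{axis}, and the loop $CD$ is its \emph{equator}. The folding produces a ball, often called a snapped ball, whose boundary consists of the two discs $ACD$ and $BCD$. A triangulation is \emph{reduced} if no edge is the equator of two different folded tetrahedra.
\end{definition}

\begin{lemma}\label{lem:lower}
There are at least $n^{n/3-o(n)}$ one-vertex triangulations with $n$ tetrahedra.
\end{lemma}

\begin{proof}
First let $n=3m$. Take folded tetrahedra $\Delta_i$, $i\in\Z/2m$, and $m$ further tetrahedra. In each of the latter, choose two opposite edges and call them \emph{rims}. Each face of such a tetrahedron contains exactly one rim. Given a partition of $\Z/2m$ into pairs, number the rims so that the two rims of each tetrahedron form a pair. Glue one of the faces at the $i$th rim to a free face of~$\Delta_i$ and the other to a free face of~$\Delta_{i+1}$. In both cases use the unique orientation-reversing map taking the rim to the equator.

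The result is connected and has no free faces. All rims and equators form one edge, which is a loop. Every vertex of every tetrahedron is identified with an endpoint of this loop, so there is only one vertex. The axes give $2m$ more edges. Each of the $m$ unfolded tetrahedra gives at least one further edge, since its edges other than the rims are not identified with edges of other unfolded tetrahedra, with rims or with axes. The number $E$ of edges is therefore at least $3m+1$. The link has $2E$ vertices, $6n$ edges and $4n$ triangles, so its Euler characteristic is $2E-2n\ge2$. Hence it is a sphere.

Going around the common equator, we read off the partition up to a rotation or reflection of $\Z/2m$. We thus obtain at least $(2m-1)!!/(4m)=n^{n/3-o(n)}$ triangulations. For other values of~$n$, apply one or two Pachner $2$--$3$ moves. Such a move keeps the vertices, adds a tetrahedron, and can be undone in only $O(n)$ ways.
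\end{proof}

Let $T_n(s)$ be the number of triangulations with $n$ tetrahedra whose manifold has at most $s$ summands $S^1\times S^2$ in its prime decomposition.

\begin{lemma}\label{lem:split}
Let $\theta>0$. If there are at most $n^{\theta n+o(n)}$ reduced triangulations with $n$ tetrahedra, then $T_n(s)\le n^{\theta n+s+o(n)}$, uniformly in~$s$.
\end{lemma}

\begin{proof}
In a folded tetrahedron, the equator and the midpoint of the axis span a disc that cuts the tetrahedron into two \emph{halves}. If two folded tetrahedra have the same equator, their discs form an embedded sphere. Cut the manifold along this sphere, and on each side glue the two discs to each other. Topologically, this amounts to capping both sides with balls. Combinatorially, the four halves are regrouped into two new folded tetrahedra. We obtain one or two triangulations, with the same total number of tetrahedra and one more vertex.

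Start with a triangulation counted by $T_n(s)$, and repeat this operation until all components are reduced. Suppose that this takes $j\le4n$ steps and leaves $c$ components. Exactly $c-1$ of the spheres were separating, and each of the others removed a summand $S^1\times S^2$. Hence $j\le s+c-1$.

Order the components in any of the $c!$ ways. The original triangulation is determined by the following data.
\begin{itemize}
\item The sequence of components. For each $\varepsilon>0$ there is an $A\ge1$ such that, for all~$m$, at most $Am^{(\theta+\varepsilon)m}$ reduced triangulations have $m$ tetrahedra. So there are at most $(2A)^nn^{(\theta+\varepsilon)n}$ sequences.
\item The tetrahedra that were cut into halves, with their axes. There are at most $7^n$ choices.
\item A permutation of the at most $2n$ halves that is a product of $j$ transpositions. It is determined by the images of all but one element of each cycle, that is, of at most $j$ elements. There are at most $4^n(2n)^j$ choices.
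\end{itemize}
These data also determine the ordered partition of the halves and uncut tetrahedra into components. So each triangulation arises from at least $c!/(12n)$ sets of data. For a constant $C$ depending on~$\varepsilon$, we get
\[
T_n(s)\le C^n n^{(\theta+\varepsilon)n+s}\sum_c\frac{n^c}{c!}\le (eC)^n n^{(\theta+\varepsilon)n+s}.\qedhere
\]
\end{proof}

We now define the quantity that measures how many choices are needed to rebuild a gluing.

\begin{definition}[sheets and cost]
Let $y$ be a vertex of a gluing~$X$. In each tetrahedron having some but not all of its vertices at~$y$, take the normal triangle or quadrilateral that separates these vertices from the others. These discs form a compact orientable surface. Its components are the \emph{sheets} at~$y$. The vertices and edges of a sheet are called \emph{points} and \emph{arcs}.

The points of the sheets at~$y$ correspond to the edges at~$y$ that are not loops. The \emph{colour} of a point is the other endpoint of its edge. Each triangle with one or two vertices at~$y$ carries one arc of these sheets. This is a boundary arc exactly when the triangle is a free face.

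Order the vertices of $X$ uniformly at random. A point of a sheet $\Sigma$ at $y$ is \emph{early} if its colour precedes~$y$. The \emph{early graph} of $\Sigma$ consists of the early points and the arcs joining them. Let $\cost(\Sigma)$ be the expected number of components of this graph, and let $\cost(X)$ be the sum of the costs of all sheets.
\end{definition}

For a gluing $X$, we write $n$, $V$ and $b$ for its numbers of tetrahedra, vertices and free faces.

\begin{lemma}\label{lem:code}
Let $\mathcal F$ be a class of triangulations, and let $\theta>0$. Suppose that
\[
\cost(X)\le\theta n+V+3b
\]
for every gluing $X$ obtained from a member of $\mathcal F$ by ungluing some faces. Then $\mathcal F$ has at most $n^{\theta n+o(n)}$ members with $n$ tetrahedra.
\end{lemma}

\begin{proof}
Fix a large~$L$. Below, $C$ denotes constants depending only on~$L$. By a theorem of Lipton and Tarjan~\cite{LT80}, one can delete $O(N/\sqrt L)$ vertices from a planar graph with $N$ vertices so that every remaining component has at most $L$ vertices. Apply this to the adjacency graph of the $4n$ corners of a triangulation, which is planar because the links are spheres. Unglue all faces that meet the deleted corners. We obtain a gluing $X$ with $b=O(n/\sqrt L)$ in which every link has at most $L$ corners. We fix one such $X$ for each triangulation.

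Order the vertices of $X$ and list their links in this order. There are at most $C^n$ possible lists. An edge of $X$ matches the angles of corners at one of its ends with the angles at its other end, two angles being matched when they lie on the same edge of a tetrahedron. The matching reverses the orientation, so it is determined by one matched pair. We call an edge \emph{known} once its matching is given. When all edges are known, we know which corners form each tetrahedron, and hence we know~$X$. The triangulation can then be recovered in at most $C^nn^b$ ways.

Since the links are bounded, all loops can be made known in at most $C^n$ ways. Furthermore, \emph{if two sides of a triangle are known, then so is the third}. Indeed, starting from the corner between the two sides, their matchings lead to the other two corners of the face and give a matched pair for the third side. This rule can be applied to all corners repeatedly, and needs no additional data.

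Suppose that the loops and all edges between vertices preceding $y$ are known. Let two early points at $y$ be joined by an arc. The third side of the triangle carrying this arc is a loop or joins two vertices preceding~$y$, so it is known. Thus, if the edge of one of the two points is known, so is the edge of the other. By induction on~$y$, it suffices to specify one matched pair for each component of each early graph. If there are $g$ components in all, this can be done in at most $2^{12n}(12n)^g\le C^nn^g$ ways.

The mean of $g$ is $\cost(X)\le6n$. By Markov's inequality, at least $V!/(6n+1)$ orders satisfy $g\le\cost(X)+1$. Our description determines the triangulation together with $X$ and the order, so at most $12n$ orders give the same description. The number of members of $\mathcal F$ with $n$ tetrahedra is therefore at most
\[
C^nn^{\theta n+O(n/\sqrt L)}\sum_V\frac{n^V}{V!}\le (eC)^nn^{\theta n+O(n/\sqrt L)}.
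\]
The constant in the $O$-term is absolute and $L$ is arbitrary, so the lemma follows.
\end{proof}

To estimate the cost, we need some notation for a single sheet.

\begin{definition}[patches, base triangles and strips]
Let $\Sigma$ be a sheet at~$y$. A \emph{patch} is a component of the graph formed by all points of $\Sigma$ and the arcs whose ends have the same colour. Two patches are \emph{adjacent} if an arc joins them. Adjacent patches have different colours.

An arc is \emph{transverse} if its triangle has two vertices at~$y$. The ends of such an arc have the same colour. A \emph{base triangle} is a disc of $\Sigma$ lying in a tetrahedron with three vertices at~$y$. All three sides of a base triangle are transverse, a quadrilateral has two opposite transverse sides, and the other discs have none. Hence the quadrilaterals line up across transverse arcs into \emph{strips}. A strip is closed, or each of its ends is a side of a base triangle or a boundary arc. We allow strips that consist of a single transverse arc. All tetrahedra along a strip share one loop at~$y$.
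\end{definition}

Let $h$ be the genus of~$\Sigma$. Let $P$, $\beta$ and $b_\Sigma$ be its numbers of patches, base triangles and boundary arcs. Let $d$ be the number of points minus~$P$, and put
\[
a=\tfrac12\,\#\{\text{triangles of }\Sigma\}+\#\{\text{quadrilaterals of }\Sigma\}.
\]
By Euler's formula, $\Sigma$ has $\chi(\Sigma)+a+b_\Sigma/2$ points. Therefore
\begin{equation}\label{eq:euler}
P\le 2-2h-d+a+b_\Sigma/2.
\end{equation}

The identifications among the four vertices of a tetrahedron give it one of the \emph{types} $4$, $31$, $22$, $211$, $1111$. Its contribution to the sum of $a$ over all sheets is $0$ for type~$4$, is $1$ for type~$31$, and is $2$ for the other types. Each tetrahedron of type $31$ contains one base triangle, and the other types contain none. A free face carries at most three arcs. Thus
\begin{equation}\label{eq:sums}
\sum_\Sigma(a+\beta)\le2n,\qquad \sum_\Sigma b_\Sigma\le3b.
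\end{equation}

\begin{lemma}\label{lem:closed}
Let $\Sigma$ be a closed sheet at~$y$. Then $\beta$ is even. If $\beta=0$, then $\Sigma$ is the only sheet at~$y$. If $\beta=2$, then $h\ge1$ or $d\ge2$.
\end{lemma}

\begin{proof}
The $3\beta$ sides of base triangles are paired by strips, so $\beta$ is even.

Let $\beta=0$, and consider the corners at $y$ of the tetrahedra containing discs of~$\Sigma$. Such a tetrahedron has at most two vertices at~$y$. So each of its faces at $y$ carries an arc of~$\Sigma$ and is glued to another such tetrahedron. The link is connected, so these are all the corners at~$y$. Hence there is no other sheet at~$y$.

Let $\Sigma$ be a sphere with exactly two base triangles $F$ and~$F'$. A side of $F$ whose ends coincide is a closed curve, which separates~$\Sigma$. It is a single transverse arc, so by parity it has an odd number of base triangles on each side. That is, it separates $F$ from~$F'$. The regions lying beyond two such sides of $F$ would be disjoint, so $F$ has at most one such side. The same holds for~$F'$.

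If $F$ has three distinct points, then $d\ge2$, as they lie in one patch. Otherwise $F$ has one closed side and one further point~$u$, which lies strictly on the same side of this curve as~$F$. Then $F'$ has two distinct points, both different from~$u$. An arc of $F$ at $u$ and an arc of $F'$ with distinct ends form a forest of two arcs within patches. Again $d\ge2$.
\end{proof}

Both cost estimates rest on the following observation. List the patches of a sheet at $y$ so that each one after the first is adjacent to a previous one. A component of the early graph is a union of patches. The first of them in the list is early, while none of its previously listed neighbours is. For a given patch, the probability of this event is
\begin{equation}\label{eq:prob}
\begin{cases}
1/2&\text{for the first patch,}\\
\le1/6&\text{for any other patch,}\\
\le1/12&\text{if its previous neighbours have at least two colours.}
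\end{cases}
\end{equation}
Indeed, in the last two cases the colour of the patch must precede~$y$, and $y$ must precede one, respectively two, other specified vertices.

\begin{lemma}\label{lem:third}
Every gluing $X$ satisfies $\cost(X)\le n/3+V+3b$.
\end{lemma}

\begin{proof}
By \eqref{eq:prob} and \eqref{eq:euler},
\[
\cost(\Sigma)\le\frac12+\frac{P-1}6\le\frac{a+\beta}6+\Bigl(\frac{4-2h-d-\beta}6+\frac{b_\Sigma}{12}\Bigr).
\]
If $\Sigma$ has boundary, the term in parentheses is at most~$b_\Sigma$. If $\Sigma$ is closed and $\beta>0$, it is at most $0$ by Lemma~\ref{lem:closed}. The remaining sheets number at most~$V$ by the same lemma, and for them it is less than~$1$. Now sum over the sheets and use~\eqref{eq:sums}.
\end{proof}

\begin{lemma}\label{lem:gap}
If $X$ is obtained from a reduced triangulation by ungluing some faces, then $\cost(X)\le 0.33\,n+V+3b$.
\end{lemma}

\begin{proof}
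Call a triangle of $X$ \emph{rainbow} if its three vertices are distinct. The arcs joining different patches are those carried by rainbow triangles. A tetrahedron of type $1111$ has four rainbow faces, one of type $211$ has two, and the others have none. So the tetrahedra of type $211$ link the rainbow triangles into \emph{chains}. A chain is either a closed \emph{ring}, or it stops in each direction at a free face or at a tetrahedron of type~$1111$. All triangles of a chain have the same three vertices. At each of these vertices, all arcs of the chain join the same two patches.

The rings with only one tetrahedron are the folded tetrahedra of type~$211$. The quadrilateral in such a tetrahedron has two opposite sides identified, and we call the resulting annulus a \emph{cuff}. Its two boundary arcs are transverse and have different colours, and its strip crosses its core curve once. Since the triangulation is reduced, \emph{no strip contains two cuffs}.

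\smallskip
\emph{Step 1: cuffs.}
In a sheet $\Sigma$, choose a maximal family of cuffs whose cores together do not separate~$\Sigma$. We call these cuffs \emph{discarded}. There are at most $h$ of them. Let $k$ be the number of other cuffs, which we call \emph{kept}. Let $q$ be the number of quadrilaterals of $\Sigma$ that are not cuffs.

By maximality, the cores of all cuffs cut $\Sigma$ into $k+1$ parts, and the two sides of a kept core lie in different parts. Suppose $k\ge1$. Then every part borders a kept core. The strip entering the part across this core meets no other core, so it ends at a base triangle or a boundary arc in that part. Hence
\begin{equation}\label{eq:k}
k=0\quad\text{or}\quad k\le\beta+b_\Sigma-1.
\end{equation}
We also claim that
\begin{equation}\label{eq:q}
\text{if $\Sigma$ is closed, $\beta=2$ and $k=1$, then $q\ge1$ or $h\ge2$.}
\end{equation}
Suppose that $q=0$. The strip through the kept cuff joins the two base triangles $F$ and~$F'$, which therefore have different colours. It follows that every strip from $F$ to $F'$ contains a cuff, and that a strip from $F$ to itself contains no quadrilateral. If three strips join $F$ to~$F'$, then the cores of two of their cuffs together do not separate, so $h\ge2$.

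Otherwise, the other two sides of $F$ are glued directly to each other. Then two faces of the tetrahedron containing $F$ are identified by a map fixing the vertex that is not at~$y$. The only such map that reverses orientation is a folding. Its equator is the loop of the strip from $F$ to~$F'$, which is also the equator at the kept cuff. This contradicts reducedness and proves~\eqref{eq:q}.

\smallskip
\emph{Step 2: listing the patches.}
Start with any patch. Whenever some unlisted patch has listed neighbours of two colours, list it, and call this a \emph{good} step. When there is no such patch, list a patch $Q$ joined to a listed patch $Q_0$ by an arc that does not cross the core of a discarded cuff. This is possible because the discarded cores do not separate. Call this a \emph{bad} step, and say that it \emph{uses} the chain carrying the arc. A chain is used at most once at each of its three vertices.

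Suppose that a used chain stops at a tetrahedron of type~$1111$. Then $\Sigma$ has a triangle with points in $Q_0$, in~$Q$, and in a patch $Q_1$ of a third colour. The patch $Q_1$ was unlisted, for otherwise $Q$ would have been available for a good step. Once $Q$ is listed, $Q_1$ is available, so the next step is good. Any other used chain is a ring or gives a boundary arc of~$\Sigma$.

Let $P_1$ and $P_2$ be the numbers of bad and good steps, and let $r$ be the number of rings used in~$\Sigma$. We have shown that $P_1-P_2\le r+b_\Sigma$, and we have $P_1+P_2=P-1$. By \eqref{eq:prob} and~\eqref{eq:euler},
\begin{equation}\label{eq:second}
\begin{split}
\cost(\Sigma)\le\frac12+\frac{P_1}6+\frac{P_2}{12}
&=\frac12+\frac{P-1}8+\frac{P_1-P_2}{24}\\
&\le\frac58-\frac h4-\frac d8+\frac a8+\frac r{24}+\frac{b_\Sigma}8 .
\end{split}
\end{equation}

\emph{Step 3: summation.}
We charge the terms $a/8$ and $r/24$ to tetrahedra. Each use of a ring is shared equally among its tetrahedra, with one exception. The use of a one-tetrahedron ring in the sheet containing its cuff stays with that sheet. Such a cuff is kept, so the sheet retains at most $k/24$. The charge of a tetrahedron is at most:
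\[
\begin{array}{c|ccccc}
\text{type}&4&31&22\text{ or }1111&211,\text{ not folded}&211,\text{ folded}\\ \hline
\text{charge}\rule{0pt}{13pt}&0&\frac18&\frac14&\frac14+\frac12\cdot\frac3{24}=\frac5{16}&\frac14+\frac2{24}=\frac13
\end{array}
\]
Compare these charges with $0.33$. Each base triangle accounts for a saving of $0.205$. Each quadrilateral other than a cuff accounts for a saving of at least $0.0175$. Each cuff accounts for an excess of $1/300$, and $\Sigma$ has at most $h+k$ cuffs. So \eqref{eq:second} gives $\cost(X)\le0.33\,n+\sum_\Sigma e(\Sigma)$, where
\[
e(\Sigma)=0.625-0.246\,h-0.125\,d+0.045\,k-0.205\,\beta-0.0175\,q+0.125\,b_\Sigma .
\]
We estimate this with the help of Lemma~\ref{lem:closed} and~\eqref{eq:k}.
\begin{itemize}
\item If $\Sigma$ has boundary, then $e(\Sigma)\le0.625+0.17\,b_\Sigma\le b_\Sigma$.
\item If $\Sigma$ is closed and $\beta=0$, then $k=0$ and $e(\Sigma)<1$. There are at most $V$ such sheets.
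\item If $\Sigma$ is closed and $\beta\ge4$, then $e(\Sigma)\le0.58-0.16\,\beta<0$.
\item If $\Sigma$ is closed and $\beta=2$, then $k\le1$, and $h\ge1$ or $d\ge2$. For $k=0$ we get $e(\Sigma)\le-0.031$. For $k=1$, \eqref{eq:q} gives $e(\Sigma)\le-0.031+0.045-0.0175<0$.
\end{itemize}
Together with \eqref{eq:sums}, this yields $\sum_\Sigma e(\Sigma)\le V+3b$.
\end{proof}

Lemmas \ref{lem:code} and~\ref{lem:third}, applied to the class of all triangulations, give an upper bound matching Lemma~\ref{lem:lower}.

\begin{thm}\label{th:count}
The number of triangulations of closed orientable $3$-manifolds with $n$ tetrahedra is $n^{n/3+o(n)}$. The same holds for one-vertex triangulations.
\end{thm}

By Lemmas \ref{lem:code} and~\ref{lem:gap}, there are at most $n^{0.33n+o(n)}$ reduced triangulations with $n$ tetrahedra. This gives our main result.

\begin{thm}\label{th:main}
Uniformly in $s$, we have
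\[
T_n(s)\le n^{0.33n+s+o(n)}.
\]
Consequently, for a uniformly random triangulation of a closed orientable $3$-manifold $M$ with $n$ tetrahedra,
\begin{gather*}
\mathbb P(M\text{ is hyperbolic})\le\mathbb P(M\text{ is irreducible})\le n^{-n/300+o(n)},\\
\mathbb P(M\text{ has at most $n/400$ summands }S^1\times S^2)\le n^{-n/1200+o(n)}.
\end{gather*}
The same estimates hold for a uniformly random one-vertex triangulation, and for a uniformly random gluing of $n$ labelled tetrahedra conditioned to be a triangulation.
\end{thm}

\begin{proof}
The first inequality follows from Lemma~\ref{lem:split} with $\theta=0.33$. A hyperbolic manifold is irreducible, and an irreducible manifold has no summand $S^1\times S^2$. Take $s=0$ and $s=n/400$, and divide by the lower bound of Lemma~\ref{lem:lower}. That bound already holds for one-vertex triangulations. Labelling the tetrahedra weights each triangulation by the reciprocal of its number of automorphisms, which changes probabilities by a factor of at most $12n$.
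\end{proof}

\begin{remark}
The constants in Theorem~\ref{th:main} have not been optimized. We expect a typical triangulation to resemble those of Lemma~\ref{lem:lower} and to have $(1/3-o(1))n$ summands $S^1\times S^2$. Our theorems count triangulations rather than homeomorphism types, and they allow triangulations that are not simplicial complexes. They imply that at most $n^{0.33n+o(n)}$ closed orientable irreducible manifolds can be triangulated with $n$ or fewer tetrahedra. They do not decide what proportion of these manifolds is hyperbolic.
\end{remark}

\end{document}
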